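\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[The Amrein--Berthier theorem for long wave equations]{The Amrein--Berthier theorem for the Korteweg--de Vries, Benjamin--Ono and intermediate long wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A real solution of the Korteweg--de Vries, Benjamin--Ono or intermediate long wave equation on the line, in a Sobolev space of sufficiently high order, is shown to be zero if at each of two different times it vanishes outside a set of finite measure. The sets may be dense and no smallness or rate of decay is assumed. The result holds for every polynomial flux and for a general class of dispersion relations growing at least quadratically. It follows from the stronger fact that a solution which agrees with analytic functions off two such sets is itself analytic. Furthermore, the $L^2$ norm of a solution is controlled by its mass outside the two sets, with a constant that depends on the sets only through their measures.
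\end{abstract}

\maketitle

\section{Introduction}

Let $D=-i\partial_x$ and, for a real function $\omega$ on the line, let
\[
U(t)=e^{it\omega(D)},\qquad t\in\bR,
\]
be the associated unitary group on $L^2(\bR)$. Fix $T>0$. When $\omega(\xi)=\xi^2$ the operator $U(T)$ differs from the Fourier transform only by a dilation and unimodular factors. The theorem of Benedicks \cite{ben} and of Amrein and Berthier \cite{amr-ber} then says that $f$ and $U(T)f$ cannot both vanish outside sets of finite measure unless $f=0$, and Nazarov \cite{naz} gives a quantitative form of this. (See Wang, Wang and Zhang \cite{wwz}, and Wang and Wang \cite{wan-wan} for $\omega(\xi)=\xi^3$.) The classical proofs form linear combinations of translates of $f$. We are concerned here with the nonlinear equation
\begin{equation}\label{e:main}
\partial_tu=i\omega(D)u-\partial_xg(u),\qquad (t,x)\in[0,T]\times\bR,
\end{equation}
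where $g$ is a real polynomial with $g(0)=g'(0)=0$. For $g(u)=u^2/2$ the choices
\[
\omega(\xi)=\xi^3,\qquad \omega(\xi)=\xi|\xi|,\qquad \omega(\xi)=\xi^2\coth(\delta\xi)-\xi/\delta
\]
give the Korteweg--de Vries (KdV), Benjamin--Ono (BO) and intermediate long wave (ILW) equations.

We prove that the theorem of Benedicks, Amrein and Berthier holds for these equations. If $u$ is a real solution which is bounded in $H^s(\bR)$, and if the sets
\[
\{x:u(0,x)\neq0\},\qquad \{x:u(T,x)\neq0\}
\]
have finite measure, then $u=0$. Here $s=15$ suffices for KdV and $s=13$ for BO and ILW; we have not tried to lower these values. Complete integrability is not used. The polynomial $g$ is arbitrary, and the hypotheses on $\omega$, given in Section 2, also allow $\xi|\xi|^\alpha$ for all $\alpha\geq1$, the Benjamin symbol $\xi^3+\beta\xi|\xi|$ and the Kawahara symbol $\xi^5+\beta\xi^3$.
\bigskip

The problem of how small the support of a nonlinear wave can be at two times has mostly been studied for sets which omit a half-line. Zhang \cite{zha} showed by inverse scattering that a KdV solution which vanishes on the same half-line at two times is zero. Bourgain \cite{bou} treated general equations whose solutions have compact support throughout an interval of time. Kenig, Ponce and Vega \cite{kpv-support} obtained the half-line theorem for generalised KdV equations and, with Escauriaza \cite{ekpv}, replaced vanishing by a sharp rate of decay. A set of finite measure can be dense, and so it provides neither a half-line nor an exponential weight with which to start these arguments.

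Less is known when $\omega(D)$ is nonlocal. For BO, Iorio \cite{ior} proved uniqueness from polynomial decay at three times, and Fonseca, Linares and Ponce \cite{flp} showed that two times do not suffice at that rate of decay. Kenig, Ponce and Vega \cite{kpv-bo} proved uniqueness for BO and ILW from vanishing on an open set of space-time. See \cite{lin-pon} for a survey and \cite{flmprr} for a recent account of the contrast with KdV. To our knowledge the case of supports of finite measure has been open for all the nonlinear equations above, and for BO and ILW we know of no published two-time theorem even for compact supports.

As a replacement for superposition we differentiate the equation. The derivatives $\partial_x^ku$ vanish off the same two sets $E$ and $F$, and they solve one fixed linear equation with different source terms. Since $1_FU(T)1_E$ is a Hilbert--Schmidt operator one can hope to bound each derivative by those of lower order, and so to prove that $u$ is analytic in $x$. The idea of obtaining analyticity from a linear estimate which holds modulo a compact term appears, for the time variable, in Hale and Raugel \cite{hal-rau} and in Laurent and Loyola \cite{lau-loy}.

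The main difficulty is the derivative in the nonlinear term. For BO, for example, the flow map is not $C^2$ on any space $H^s(\bR)$ \cite{mst}. Here we use the hypothesis of finite measure a second time. It forces the derivatives of $u$ to be integrable, and this allows local smoothing estimates, in the form introduced by Kenig, Ponce and Vega \cite{kpv-small}, to recover a full derivative. When $\omega$ grows quadratically nothing is left to spare. In that case we also need a gauge transformation, as in Hayashi and Ozawa \cite{hay-oza} and Tao \cite{tao}, and a parametrix which retains the Hilbert--Schmidt property.

The argument proves more than is stated above. If $u(0)$ and $u(T)$ agree off sets of finite measure with functions in a natural analytic class, then they agree with them everywhere. See Theorem \ref{t:main}. In particular a soliton is determined, among all solutions, by its values off two such sets. We also obtain, in Theorem \ref{t:obs}, the inequality
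\[
\|u(0)\|_{L^2(\bR)}\leq C\big(\|u(0)\|_{L^2(\bR\setminus E)}+\|u(T)\|_{L^2(\bR\setminus F)}\big)
\]
for solutions of any size. The constant depends only on the equation, on $T$, on $|E|+|F|$ and on a bound for $u$ in $H^s$. Inequalities of this kind are studied for KdV equations and bounded sets by Li and Wang \cite{li-wan}, and for nonlinear Schr\"odinger and Hartree equations in \cite{wlh,hartree}.

\section{Preliminaries}

We first fix the class of equations and collect some facts about the linear group. We write $\|\cdot\|_p$ for the norm of $L^p(\bR)$, $\partial$ for $\partial_x$, $E^c$ for $\bR\setminus E$, and $\la\xi\ra=(1+\xi^2)^{1/2}$.

Let $\alpha\geq1$. A locally Lipschitz function $\omega:\bR\to\bR$ is said to have \emph{type} $\alpha$ if, for some $\xi_0\geq1$ and $C\geq1$, it is $C^2$ on $\{|\xi|\geq\xi_0\}$ and satisfies there
\begin{equation}\label{e:type}
C^{-1}|\xi|^\alpha\leq|\omega'(\xi)|\leq C|\xi|^\alpha,\qquad
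C^{-1}|\xi|^{\alpha-1}\leq|\omega''(\xi)|\leq C|\xi|^{\alpha-1}.
\end{equation}
In \eqref{e:main} we always assume that $\omega$ is odd and of type $\alpha\geq1$. If $\alpha=1$ we assume in addition that there is a real polynomial $q(\xi)=c\xi^2+c_1\xi+c_0$, with $c\neq0$, such that
\begin{equation}\label{e:quad}
\omega(\xi)=q(\xi)+O(1/\xi)\quad\text{as }\xi\to+\infty.
\end{equation}
All the examples of the introduction satisfy these conditions. We write $g(u)=\sum_{n=2}^dg_nu^n$ and fix an integer
\[
s\geq2\alpha+11.
\]

By a \emph{solution} we mean a real function $u\in L^\infty(0,T;H^s(\bR))$ which satisfies \eqref{e:main}. Then $\partial_tu\in L^\infty(0,T;H^1)$, so $u$ is continuous and $u(t)\in H^s$ for every $t\in[0,T]$. Multiplying the equation by $u$ shows that $\|u(t)\|_2$ is constant. The difference $v$ of two solutions satisfies $\partial_tv=i\omega(D)v-\partial(bv)$ with $b$ real and $\partial b$ bounded. Thus, by the same computation and Gronwall's inequality, a solution is determined by $u(0)$.

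We use two classical results. The first is van der Corput's lemma \cite[Chapter VIII, \S1.2]{ste}. If $\phi$ is real and $C^2$ on a bounded interval $I$, with $|\phi''|\geq\lambda>0$, and $\sigma$ is $C^1$, then
\begin{equation}\label{e:vdc}
\Big|\int_Ie^{i\phi}\sigma\,d\xi\Big|\leq C\lambda^{-1/2}\Big(\sup_I|\sigma|+\int_I|\sigma'|\,d\xi\Big)
\end{equation}
with $C$ absolute. The second is the Calder\'on--Vaillancourt theorem, in the form given in \cite{hwa}. For a continuous symbol $\sigma(x,\xi)$ on $\bR^2$ the pseudodifferential operator $\sigma(x,D)$ satisfies
\begin{equation}\label{e:cv}
\|\sigma(x,D)\|_{L^2\to L^2}\leq C\max_{\mu,\nu\in\{0,1\}}\|\partial_x^\mu\partial_\xi^\nu\sigma\|_{L^\infty(\bR^2)}.
\end{equation}

Two elementary facts are also needed. If $f\in H^k(\bR)$ vanishes almost everywhere on a measurable set, then so do $\partial f,\dots,\partial^kf$. If $K$ is a compact operator on $L^2(\bR)$, then for every $\varepsilon>0$ there is $C_\varepsilon$ with
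\begin{equation}\label{e:compact}
\|Kf\|_2\leq\varepsilon\|f\|_2+C_\varepsilon\|f\|_{H^{-1}}.
\end{equation}
This holds because unit vectors of $L^2$ which tend to zero in $H^{-1}$ tend to zero weakly.

\begin{prop}\label{p:HS}
There is a constant $\kappa>0$, depending on $\omega$ and $T$, such that for all sets $E,F$ of finite measure the operator $1_FU(T)1_E$ has Hilbert--Schmidt norm at most $\kappa|E|^{1/2}|F|^{1/2}$.
\end{prop}

\begin{proof}
Since $\alpha\geq1$, the function $|\omega''|$ is bounded below on $\{|\xi|\geq\xi_0\}$. By \eqref{e:vdc} the kernel
\[
\frac1{2\pi}\int_{-R}^Re^{i(x-y)\xi+iT\omega(\xi)}\,d\xi
\]
of $U(T)1_{[-R,R]}(D)$ is bounded by a constant $\kappa$ independent of $R$. Now let $R\to\infty$, and note that the Hilbert--Schmidt norm is lower semicontinuous for strong convergence.
\end{proof}

\begin{prop}\label{p:L1}
Let $r$ be the integer part of $\alpha+3/2$. For $|t|\leq T$,
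\[
\|U(t)f\|_1\leq C\|f\|_{W^{r,1}},\qquad \|\omega(D)f\|_1\leq C\|f\|_{W^{r+1,1}}.
\]
\end{prop}

\begin{proof}
The functions $e^{it\omega(\xi)}(1+i\xi)^{-r}$ and $\omega(\xi)(1+i\xi)^{-r-1}$ and their first derivatives are $O(\la\xi\ra^{\alpha-r})$. Since $r>\alpha+1/2$ these functions are bounded in $H^1(\bR)$, and so their inverse Fourier transforms are bounded in $L^1(\bR)$.
\end{proof}

\section{Local smoothing}

We now prove the smoothing estimates in the generality that we need. The norms are modelled on those of \cite{kpv-small}.

Choose a real function $\chi\in C_c^\infty(-1,1)$ whose translates $\chi_j=\chi(\cdot-j)$, $j\in\bZ$, have sum $1$. Then $\tilde\chi_j=\chi_{j-1}+\chi_j+\chi_{j+1}$ equals $1$ on the support of $\chi_j$. For distributions on $(0,T)\times\bR$ put
\begin{gather*}
\|v\|_{S^\sigma}=\sup_j\|\chi_jv\|_{L^2(0,T;H^\sigma)},\qquad
\|f\|_{N^\sigma}=\sum_j\|\chi_jf\|_{L^2(0,T;H^\sigma)},\\
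\|b\|_Z=\sum_j\ \sup_{[0,T]\times[j-2,j+2]}\big(|b|+|\partial b|\big).
\end{gather*}
The norm of $Z$ is submultiplicative, and translations in $x$ are uniformly bounded on all three spaces.

Let $|\sigma|\leq1$. Bounded Lipschitz functions of $x$ are multipliers of $H^\sigma$. Hence a function which is bounded together with its $x$-derivative multiplies each of $S^\sigma$, $N^\sigma$ and $Z$, and
\begin{equation}\label{e:product}
\|bv\|_{N^\sigma}\leq C\|b\|_Z\|v\|_{S^\sigma}.
\end{equation}
Inserting the functions $\tilde\chi_j$ we also have
\begin{equation}\label{e:dual}
\|\partial v\|_{S^{\sigma-1}}\leq C\|v\|_{S^\sigma},\qquad
\int_0^T|\la f,v\ra|\,dt\leq C\|f\|_{N^{-\sigma}}\|v\|_{S^\sigma}.
\end{equation}
From now on let
\[
\theta=\min(\alpha/2,1),\qquad \|v\|_X=\sup_{0\leq t\leq T}\|v(t)\|_2+\|v\|_{S^\theta}.
\]
Thus $\theta\geq1/2$, with equality only when $\alpha=1$. By interpolation, for $\sigma<\theta$ and $\varepsilon>0$,
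\begin{equation}\label{e:interp}
\|v\|_{S^\sigma}\leq\varepsilon\|v\|_X+C_\varepsilon\sup_t\|v(t)\|_{H^{-1}}.
\end{equation}

In the rest of this section $\omega$ is any function of type $\alpha$, not necessarily odd.

\begin{lemma}\label{l:resolvent}
For $\tau\in\bR$ let $m_\tau(\xi)=(1+i\tau-i\omega(\xi))^{-1}$. Then the operators $\chi_jm_\tau(D)\tilde\chi_k:H^{-\theta}\to H^\theta$ are bounded uniformly in $j$, $k$ and $\tau$.
\end{lemma}

\begin{proof}
The function $\omega$ is strictly monotone on each of the half-lines $\pm\xi\geq\xi_0$. So there are at most two points $\eta$ with $|\eta|\geq\xi_0+2$ and $\omega(\eta)=\tau$, and we call these the roots. Choose $\zeta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and define $b_\tau$ by
\[
m_\tau(\xi)=b_\tau(\xi)+\sum_{\text{roots }\eta}\frac{\zeta(\xi-\eta)}{1-i\omega'(\eta)(\xi-\eta)}.
\]
We claim that $|b_\tau(\xi)|\leq C\la\xi\ra^{-\alpha}$ uniformly in $\tau$. All the terms are bounded, so we may assume that $|\xi|>\xi_0+3$.

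Suppose first that $[\xi-1,\xi+1]$ contains no root. Then $\omega-\tau$ is monotone and of constant sign on this interval, and so $|\omega(\xi)-\tau|\geq C^{-1}|\xi|^\alpha$. Each term of the sum is also $O(|\xi|^{-\alpha})$, since it vanishes unless $1<|\xi-\eta|<2$.

Suppose next that $|\xi-\eta|\leq1$ for a root $\eta$. A second root then makes no contribution. The numbers $A=\omega(\xi)-\omega(\eta)$ and $A'=\omega'(\eta)(\xi-\eta)$ satisfy
\[
|A|,|A'|\geq C^{-1}|\eta|^\alpha|\xi-\eta|,\qquad |A-A'|\leq C|\eta|^{\alpha-1}|\xi-\eta|^2.
\]
Hence $|b_\tau(\xi)|=|(1-iA)^{-1}-(1-iA')^{-1}|\leq C|\eta|^{-\alpha-1}$, and the claim follows. Since $2\theta\leq\alpha$, the operators $b_\tau(D):H^{-\theta}\to H^\theta$ are uniformly bounded.

The term belonging to a root $\eta$ is convolution with $e^{i\eta x}k_\eta(x)$. Here $k_\eta$ is the convolution of a fixed Schwartz function with the restriction of $|\omega'(\eta)|^{-1}e^{-|x/\omega'(\eta)|}$ to a half-line. So $k_\eta$ and each of its derivatives is bounded by a constant times $|\eta|^{-\alpha}$, and the kernel $\chi_j(x)k_\eta(x-y)\tilde\chi_k(y)$ defines an operator $H^{-\theta}\to H^\theta$ of norm $O(|\eta|^{-\alpha})$. Multiplication by $e^{\pm i\eta x}$ has norm $O(|\eta|^\theta)$ on $H^\theta$ and on $H^{-\theta}$. The contribution of $\eta$ is therefore $O(|\eta|^{2\theta-\alpha})=O(1)$.
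\end{proof}

\begin{prop}\label{p:smoothing}
Let $V$ be a bounded real function on $(0,T)\times\bR$, let $f\in N^{-\theta}$ and let $\tilde f\in L^1(0,T;L^2)$. If $v\in L^\infty(0,T;L^2)$ satisfies
\[
\partial_tv=i\omega(D)v+iVv+f+\tilde f,
\]
then
\[
\|v\|_X\leq C\big(\|v(0)\|_2+\|f\|_{N^{-\theta}}+\|\tilde f\|_{L^1L^2}\big),
\]
where $C$ depends only on $\omega$, $T$ and $\sup|V|$.
\end{prop}

\begin{proof}
Write $\Gamma f(t)=\int_0^tU(t-t')f(t')\,dt'$, and suppose first that $f$ lies in the dense subspace $C_c^\infty((0,T)\times\bR)$ of $N^{-\theta}$. The Fourier transform in time of $e^{-t}\Gamma f$ is $m_\tau(D)$ applied to that of $e^{-t}f$. Writing $f=\sum_k\tilde\chi_k\chi_kf$ and using Lemma \ref{l:resolvent} and Plancherel's theorem, we obtain $\|\Gamma f\|_{S^\theta}\leq C\|f\|_{N^{-\theta}}$. By \eqref{e:dual},
\[
\|\Gamma f(t)\|_2^2=2\operatorname{Re}\int_0^t\la f,\Gamma f\ra\,dt'\leq C\|f\|_{N^{-\theta}}^2.
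\]
Thus $\Gamma:N^{-\theta}\to X$ is bounded. In particular $f\mapsto\int_0^TU(-t)f(t)\,dt$ is bounded from $N^{-\theta}$ to $L^2$, and duality gives $\|U(\cdot)v_0\|_X\leq C\|v_0\|_2$. By Minkowski's inequality $\Gamma:L^1L^2\to X$ is bounded too.

The equation holds in $L^1(0,T;H^{-\alpha-1})$, and so
\[
v=U(\cdot)v(0)+\Gamma f+\Gamma(\tilde f+iVv).
\]
Gronwall's inequality now gives the required bound for $\sup_t\|v(t)\|_2$. This bounds $Vv$ in $L^1L^2$, and the bound in $X$ follows.
\end{proof}

\section{Integrability}

The product estimate \eqref{e:product} requires a coefficient which is summable in $x$, and membership of $H^s$ does not provide this. We now show that the hypothesis of finite measure does.

Let $\A$ be the class of smooth real functions $h$ for which there is $A\geq1$ with
\begin{equation}\label{e:classA}
\|\partial^kh\|_1+\|\partial^kh\|_2\leq A^{k+1}k!,\qquad k=0,1,2,\dots.
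\end{equation}
Such functions are real analytic, by Sobolev's inequality. By Cauchy's estimates $\A$ contains every real function which extends holomorphically to a strip about $\bR$ and is $O(\la x\ra^{-2})$ there.

From here until Theorem \ref{t:main} we fix a solution $u$, functions $h_0,h_T$ satisfying \eqref{e:classA}, and sets $E,F$ of finite measure, such that
\begin{equation}\label{e:hyp}
u(0)=h_0\ \text{ on }E^c,\qquad u(T)=h_T\ \text{ on }F^c.
\end{equation}
Constants may depend on these data. Put
\[
a=g'(u),\qquad \ell=2r+4,\qquad \Lambda_i=\|\partial^iu(0)\|_1+\sup_t\|\partial^ig(u(t))\|_1.
\]

\begin{lemma}\label{l:Z}
Suppose that $u$ is bounded in $H^n$, where $n\geq s$ is an integer. Then $\Lambda_i<\infty$ for $i\leq n$, and
\begin{equation}\label{e:Zbound}
\|\partial^ju\|_Z\leq C\max_{j\leq i\leq j+\ell}\Lambda_i\qquad\text{for }j+\ell\leq n,
\end{equation}
with $C$ independent of $j$ and $n$. Moreover $a$ and $\partial a$ lie in $Z$, and if $\alpha=1$ then $\partial^j\partial_ta\in Z$ for $j=0,1,2$.
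\end{lemma}

\begin{proof}
For $i\leq n$ we have $\partial^iu(0)=\partial^ih_0$ almost everywhere on $E^c$, and so
\begin{equation}\label{e:data}
\|\partial^iu(0)\|_1\leq|E|^{1/2}\|\partial^iu(0)\|_2+\|\partial^ih_0\|_1.
\end{equation}
Each term of $\partial^ig(u)$ is a product of at least two derivatives of $u$. The two of highest order are bounded in $L^2$ and any others are bounded in $L^\infty$. Thus $\Lambda_i<\infty$.

By Proposition \ref{p:L1}, applied first in Duhamel's formula and then in the equation itself,
\begin{equation}\label{e:L1u}
\sup_t\|\partial^ju\|_1\leq C\max_{j\leq i\leq j+r+1}\Lambda_i,\qquad
\sup_t\|\partial^j\partial_tu\|_1\leq C\max_{j\leq i\leq j+2r+2}\Lambda_i.
\end{equation}
The supremum of a function $b$ on a rectangle of fixed size is at most a constant times the integral over it of $|b|+|\partial b|+|\partial_tb|+|\partial\partial_tb|$. Therefore
\begin{equation}\label{e:sob}
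\|b\|_Z\leq C\sup_t\big(\|b\|_{W^{2,1}}+\|\partial_tb\|_{W^{2,1}}\big),
\end{equation}
and \eqref{e:Zbound} follows. Since $\ell+1\leq2\alpha+8\leq s$, both $u$ and $\partial u$ lie in $Z$. Hence so do $a$ and $\partial a$, because $g'(0)=0$.

Now let $\alpha=1$, so that $r=2$ and $s\geq13$. By \eqref{e:L1u}, $\partial_tu$ is bounded in $W^{7,1}$. Hence
\[
\partial_t^2u=i\omega(D)\partial_tu-\partial(a\,\partial_tu)
\]
is bounded in $W^{4,1}$, and \eqref{e:sob} gives $\partial^j\partial_tu\in Z$ for $j\leq2$. The last assertion follows from $\partial_ta=g''(u)\partial_tu$.
\end{proof}

\section{The linearised equation}

The derivatives of $u$ satisfy an equation with the transport term $a\,\partial v$. We show that its solutions are controlled, up to a term of lower order, by their values off two sets of finite measure.

The first lemma is needed only when $\alpha=1$. Fix a smooth nondecreasing function $\psi$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and put $P=\psi(D)$. Away from the diagonal $P$ has kernel $k(x-y)$, where $zk(z)$ is a Schwartz function. It follows that $\chi_jP\tilde\chi_l$ has norm $O(\la j-l\ra^{-2})$ on $H^\sigma$, and so $P$ is bounded on $S^\sigma$ and on $N^\sigma$.

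\begin{lemma}\label{l:parametrix}
Let $q$ be as in \eqref{e:quad} and let $V$ be a bounded real function with $\partial^jV\in Z$ for $j=1,2,3$. Let $W(t,t')$ be the unitary propagator of the equation $\partial_tw=iq(D)w+iVw$. Let $b$ be a bounded Lipschitz function with $b'\in L^2(\bR)$. Then
\[
1_{F'}\,W(T,0)\,bP\,1_{E'}
\]
is compact for all sets $E',F'$ of finite measure.
\end{lemma}

\begin{proof}
The commutator $[b,P]$ has kernel $(b(x)-b(y))k(x-y)$. This is square integrable, because $\|b(\cdot+z)-b\|_2\leq|z|\|b'\|_2$. As $b$ commutes with $1_{E'}$ we may therefore assume that $b=1$.

Define
\[
\Theta(t,x,\xi)=\int_0^tV\big(t',x+q'(\xi)(t-t')\big)\,dt',\qquad \Phi=e^{i\Theta}.
\]
For $1\leq j\leq4$ the function $V_j=\sup_t|\partial^jV|$ lies in $L^1\cap L^\infty$. Hence
\[
|\partial_x^j\Theta|+|\partial_\xi\partial_x^{j-1}\Theta|
\leq C\min\Big(\|V_j\|_\infty,\frac{\|V_j\|_1}{|q'(\xi)|}\Big)\leq C\la\xi\ra^{-1},\qquad 1\leq j\leq4.
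\]
So \eqref{e:cv} applies, uniformly in $t$, to the symbols $\Phi$, $\partial_x\Phi$ and $\la\xi\ra\partial_x^2\Phi$.

Put $Q(t)=\Phi(t,x,D)e^{itq(D)}$, so that $Q(0)=I$. We have $\partial_t\Phi-q'(\xi)\partial_x\Phi=iV\Phi$ and $q(\xi+D)=q(\xi)+q'(\xi)D+cD^2$. Therefore, on Schwartz functions,
\[
\big(\partial_t-iq(D)-iV\big)Q(t)=ic\,(\partial_x^2\Phi)(t,x,D)\,e^{itq(D)}.
\]
The right side is bounded from $H^{-1}$ to $L^2$, uniformly in $t$. By Duhamel's formula the same is true of $W(T,0)-Q(T)$. The operator $\la D\ra^{-1}1_{E'}$ is Hilbert--Schmidt, since $\la\xi\ra^{-1}$ and $1_{E'}$ are square integrable, and so $(W(T,0)-Q(T))P1_{E'}$ is compact.

It remains to consider $1_{F'}Q(T)P1_{E'}$. The operator $Q(T)P1_{[-R,R]}(D)$ has kernel
\[
\frac1{2\pi}\int_{-R}^Re^{i(x-y)\xi+iTq(\xi)}\Phi(T,x,\xi)\psi(\xi)\,d\xi,
\]
and for every $x$,
\begin{align*}
\int_\bR|\partial_\xi\Phi(T,x,\xi)|\,d\xi
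&\leq\int_0^T\!\int_\bR2|c|(T-t')\,V_1\big(x+q'(\xi)(T-t')\big)\,d\xi\,dt'\\
&=T\|V_1\|_1.
\end{align*}
By \eqref{e:vdc} the kernel is bounded independently of $R$. As in Proposition \ref{p:HS}, it follows that $1_{F'}Q(T)P1_{E'}$ is Hilbert--Schmidt.
\end{proof}

\begin{prop}\label{p:key}
Let $E',F'$ have finite measure. There is a constant $C$ such that every real $v$ with $\|v\|_X<\infty$ and
\begin{equation}\label{e:lin}
\partial_tv=i\omega(D)v-a\,\partial v+f+\tilde f
\end{equation}
satisfies $\|v\|_X\leq C\E$, where
\[
\E=\|v(0)\|_{L^2((E')^c)}+\|v(T)\|_{L^2((F')^c)}+\|f\|_{N^{-\theta}}+\|\tilde f\|_{L^1L^2}+\sup_t\|v(t)\|_{H^{-1}}.
\]
\end{prop}

\begin{proof}
Call a quantity \emph{negligible} if for every $\varepsilon>0$ it is at most $\varepsilon\|v\|_X+C_\varepsilon\E$, with $C_\varepsilon$ independent of $v,f,\tilde f$. We write $\rho$ for any such quantity. Since $\|v\|_X$ is finite it is enough to show that it is negligible.

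We shall find a bounded operator $Y$ on $L^2(\bR)$, with $1_{F'}Y1_{E'}$ compact, such that
\begin{equation}\label{e:two}
\|v\|_X\leq C\|v(T)\|_2+\rho,\qquad \|1_{F'}v(T)\|_2\leq2\|1_{F'}Yv(0)\|_2+\rho.
\end{equation}
This will suffice. Indeed
\[
\|1_{F'}Yv(0)\|_2\leq\|1_{F'}Y1_{E'}v(0)\|_2+\|Y\|\,\|v(0)\|_{L^2((E')^c)},
\]
which is negligible by \eqref{e:compact}. Then $\|v(T)\|_2$ is negligible, and hence so is $\|v\|_X$.

Suppose first that $\alpha>1$, so that $1-\theta<\theta$. By \eqref{e:product}, \eqref{e:dual} and \eqref{e:interp},
\[
\|a\,\partial v\|_{N^{-\theta}}\leq C\|a\|_Z\|v\|_{S^{1-\theta}}
\]
is negligible. By Proposition \ref{p:smoothing}, $\|v-U(\cdot)v(0)\|_X$ is negligible and $\|U(\cdot)v(0)\|_X\leq C\|v(0)\|_2$. Since $U(T)$ is unitary we obtain \eqref{e:two} with $Y=U(T)$. The compactness is given by Proposition \ref{p:HS}.

Suppose now that $\alpha=1$, so that $\theta=1/2$. Put $z=Pv$. Since $v$ is real,
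\[
v-z-\bar z=(1-\psi(D)-\psi(-D))v.
\]
This multiplier has compact support, and so
\begin{equation}\label{e:low}
\|v-z-\bar z\|_X\leq C\E.
\end{equation}
The equation for $z$ is
\begin{gather*}
\partial_tz=iq(D)z-a\,\partial z+Pf+f_1,\\
f_1=P\tilde f+i(\omega-q)(D)Pv-[P,a]\partial v.
\end{gather*}
By \eqref{e:quad}, $(\omega-q)(D)P$ is bounded from $H^{-1}$ to $L^2$. The same holds for $[P,a]\partial$, uniformly in $t$. To see this, note that its kernel on the Fourier side is a constant multiple of $(\psi(\xi)-\psi(\eta))\hat a(\xi-\eta)\eta$. This vanishes unless $|\eta|\leq|\xi-\eta|+2$, and so it is at most
\[
C\la\xi-\eta\ra^2|\hat a(\xi-\eta)|\la\eta\ra^{-1}.
\]
Since $a$ is bounded in $H^3$, the function $\la\xi\ra^2\hat a$ is bounded in $L^1$, and Young's inequality applies. Thus $\|Pf\|_{N^{-1/2}}+\|f_1\|_{L^1L^2}\leq C\E$.

We remove the transport term by setting
\[
\phi(t,x)=-\frac1{2c}\int_{-\infty}^xa(t,y)\,dy,\qquad w=e^{i\phi}z.
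\]
We have $e^{i\phi}q(D)e^{-i\phi}=q(D-\partial\phi)$, and the resulting first order term $-2c\,\partial\phi\,\partial w$ cancels $-a\,\partial w$. We are left with
\[
\partial_tw=iq(D)w+iVw+\beta w+e^{i\phi}(Pf+f_1),
\]
where
\[
V=\partial_t\phi,\qquad \beta=-c\,\partial^2\phi+ic(\partial\phi)^2-ic_1\partial\phi+ia\,\partial\phi.
\]
By Lemma \ref{l:Z}, $\beta\in Z$ and $V$ satisfies the hypotheses of Lemma \ref{l:parametrix}. The functions $e^{\pm i\phi}$ and their $x$-derivatives are bounded, so they multiply all the spaces concerned. In particular
\[
\|\beta w\|_{N^{-1/2}}\leq C\|v\|_{S^{-1/2}},
\]
which is negligible by \eqref{e:interp}.

Now apply Proposition \ref{p:smoothing} with $q$, which has type $1$, in place of $\omega$. It shows that $\|w-W(\cdot,0)w(0)\|_X$ is negligible. Since $W(T,0)$ is unitary it follows that
\[
\|w\|_X\leq C\|w(0)\|_2+\rho\leq C\|w(T)\|_2+\rho\leq C\|v(T)\|_2+\rho,
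\]
and also that
\[
\|1_{F'}z(T)\|_2=\|1_{F'}w(T)\|_2\leq\|1_{F'}W(T,0)w(0)\|_2+\rho.
\]
Together with \eqref{e:low} these give \eqref{e:two} for $Y=W(T,0)e^{i\phi(0,\cdot)}P$. The compactness is given by Lemma \ref{l:parametrix}.
\end{proof}

\section{Analyticity}

We now apply Proposition \ref{p:key} to the derivatives of $u$. Put
\[
X_k=\|\partial^ku\|_X.
\]
Since $\theta\geq1/2$, the estimates \eqref{e:product} and \eqref{e:dual} give
\begin{equation}\label{e:gain}
\|b\,\partial v\|_{N^{-\theta}}\leq\|b\,\partial v\|_{N^{-1/2}}\leq C\|b\|_Z\|v\|_X.
\end{equation}
This is the step at which the lost derivative is recovered.

Mollification would destroy the finiteness of the measures of the supports, and so we prove smoothness by means of finite differences.

\begin{lemma}\label{l:smooth}
$X_k<\infty$ for every $k$.
\end{lemma}

\begin{proof}
This is clear for $k\leq s-1$, because $\theta\leq1$. Suppose that $k\geq s-1$ and that $X_0,\dots,X_k$ are finite. For $0<y\leq1$ write $\tau_yf=f(\cdot+y)$ and
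\[
\Delta_y=\frac{\tau_y-I}{y}=\int_0^1\tau_{\lambda y}\,\partial\,d\lambda.
\]
By the continuity of translation in $L^1$ there is a sequence $y_n\to0$ for which
\[
E'=E\cup\bigcup_n(E-y_n),\qquad F'=F\cup\bigcup_n(F-y_n)
\]
have finite measure. Let $y=y_n$ and $v=\Delta_y\partial^ku$. Then $\|v\|_X<\infty$ and $\sup_t\|v\|_{H^{-1}}\leq X_k$. Also, by \eqref{e:hyp},
\[
\|v(0)\|_{L^2((E')^c)}\leq\|\partial^{k+1}h_0\|_2,\qquad \|v(T)\|_{L^2((F')^c)}\leq\|\partial^{k+1}h_T\|_2.
\]

By the Leibniz rule,
\[
\partial^{k+1}g(u)=a\,\partial^{k+1}u+(k+1)\,\partial a\,\partial^ku+R,
\]
where $R$ is a linear combination of products of derivatives of $u$, each of order at most $k-1$, with total order $k+1$. In each term of $\partial R$ the highest factor has order at most $k$ and the others have order at most $(k+2)/2\leq k-1$. Thus $\partial R\in L^\infty L^2$.

Since $\Delta_y(bw)=b\Delta_yw+(\Delta_yb)\tau_yw$, the function $v$ satisfies \eqref{e:lin} with
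\begin{align*}
f&=-(\Delta_ya)\,\tau_y\partial^{k+1}u-(k+1)\,\partial a\,\Delta_y\partial^ku,\\
\tilde f&=-(k+1)(\Delta_y\partial a)\,\tau_y\partial^ku-\Delta_yR.
\end{align*}
By \eqref{e:gain} and the integral formula for $\Delta_y$ we have $\|f\|_{N^{-\theta}}\leq C_k\|\partial a\|_ZX_k$. Also $\tilde f$ is bounded in $L^\infty L^2$, independently of $y$. By Proposition \ref{p:key} the norms $\|\Delta_{y_n}\partial^ku\|_X$ are bounded. Passing to weak limits we obtain $X_{k+1}<\infty$.
\end{proof}

\begin{lemma}\label{l:analytic}
There are constants $K$ and $B$ such that $X_k\leq KB^kk!$ for every $k$.
\end{lemma}

\begin{proof}
Let $k\geq1$. The function $v=\partial^ku$ satisfies \eqref{e:lin} with $\tilde f=0$ and
\[
f=-\sum_{n=2}^dg_n\sum_{\substack{j_1+\dots+j_n=k+1\\ j_1,\dots,j_n\leq k}}\frac{(k+1)!}{j_1!\cdots j_n!}\,\partial^{j_1}u\cdots\partial^{j_n}u.
\]
In each product we apply \eqref{e:gain}, with a factor of highest order in the role of $\partial v$. Proposition \ref{p:key}, for the sets $E$ and $F$, gives
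\begin{equation}\label{e:rec}
X_k\leq C\Big(A^{k+1}k!+X_{k-1}+\sum_{n=2}^d{\sum}'(k+1)!\,\frac{X_{j_1-1}}{j_1!}\prod_{\nu=2}^n\frac{\|\partial^{j_\nu}u\|_Z}{j_\nu!}\Big).
\end{equation}
Here $C$ is independent of $k$, and the primed sum is over the indices with
\[
j_1+\dots+j_n=k+1,\qquad j_2,\dots,j_n\leq j_1\leq k.
\]
For such indices $j_1\geq(k+1)/d$, while $j_2,\dots,j_n$ are at most $(k+1)/2$ and are not all zero.

Put $p=\ell+3$ and $M_k=k!\,(k+1)^{-p}$. Choose $K$ so that $X_k\leq KM_k$ for $k<dp$. We show by induction that, for a suitable $B\geq2A$,
\begin{equation}\label{e:ind}
X_k\leq KB^{(k-\ell-2)_+}M_k
\end{equation}
for all $k$. Let $k\geq dp$, so that $k\geq2\ell+6$, and assume \eqref{e:ind} for smaller indices. The constants $C$ below may depend on $K$ but not on $k$ or $B$.

For $i\leq k-2$ the induction hypothesis gives
\[
\sup_t\|\partial^iu\|_{H^1}\leq X_i+X_{i+1}\leq CB^{(i-\ell-1)_+}\,i!\,(i+1)^{1-p}.
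\]
The $L^1$ norm of a product of two or more functions is at most the product of their $H^1$ norms. The function $i\mapsto(i-\ell-1)_+$ is superadditive, and for $n\leq d$ we have
\[
\sum_{i_1+\dots+i_n=i}\ \prod_{\nu=1}^n(i_\nu+1)^{1-p}\leq C(i+1)^{1-p},
\]
since some $i_\nu$ is at least $i/d$. Hence the Leibniz rule, \eqref{e:data} and the condition $B\geq2A$ give
\[
\Lambda_i\leq CB^{(i-\ell-1)_+}\,i!\,(i+1)^{1-p},\qquad i\leq k-2.
\]
If $j\leq(k+1)/2$ then $j+\ell\leq k-2$. As $\ell+1-p=-2$, it follows from \eqref{e:Zbound} that
\[
\frac{\|\partial^ju\|_Z}{j!}\leq CB^{(j-1)_+}(j+1)^{-2}.
\]

Consider now a term of the primed sum. Since $j_1\geq p$ we have
\[
(k+1)!\,\frac{X_{j_1-1}}{j_1!}\leq KB^{j_1-\ell-3}\,\frac{(k+1)!}{j_1^{p+1}}\leq CB^{j_1-\ell-3}M_k.
\]
Since $j_2,\dots,j_n$ are not all zero, $\sum_{\nu\geq2}(j_\nu-1)_+\leq k-j_1$. So the term is at most
\[
CB^{k-\ell-3}M_k\prod_{\nu=2}^n(j_\nu+1)^{-2},
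\]
and the whole sum is at most $CB^{k-\ell-3}M_k$. The first two terms in \eqref{e:rec} obey the same bound. Thus $X_k\leq C_*B^{k-\ell-3}M_k$, with $C_*$ independent of $k$ and $B$. The choice $B=\max(2A,C_*/K)$ completes the induction.
\end{proof}

By Lemma \ref{l:analytic} and Sobolev's inequality, $u(t)$ is real analytic on $\bR$ for every $t\in[0,T]$. The functions $u(0)-h_0$ and $u(T)-h_T$ are therefore real analytic. They vanish on sets of positive measure and so they vanish identically. Recalling that $\|u(t)\|_2$ is constant, we arrive at the main theorem.

\begin{thm}\label{t:main}
Let $u$ be a solution of \eqref{e:main} and let $h_0,h_T\in\A$. If the sets
\[
\{x:u(0,x)\neq h_0(x)\},\qquad\{x:u(T,x)\neq h_T(x)\}
\]
both have finite measure, then both are empty. In particular, if $u(0)$ and $u(T)$ vanish outside sets of finite measure then $u=0$.
\end{thm}

Since a solution is determined by its initial value we also have the following corollary. It applies when $u_1$ is a soliton of KdV, BO or ILW, as the explicit profiles of these are holomorphic and $O(\la x\ra^{-2})$ in a strip.

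\begin{cor}
Let $u$ and $u_1$ be solutions of \eqref{e:main}, with $u_1(0)$ and $u_1(T)$ in $\A$. If $u$ and $u_1$ agree outside a set of finite measure at each of the times $0$ and $T$, then $u=u_1$.
\end{cor}

\section{Observability}

We now turn Theorem \ref{t:main} into an inequality. For small solutions we need the linear inequality with a constant which is uniform in the sets. The choice of translates in the next proof is that of Amrein and Berthier \cite{amr-ber}.

\begin{lemma}\label{l:linear}
For every $m>0$ there is a constant $C$ such that
\[
\|f\|_2\leq C\big(\|f\|_{L^2(E^c)}+\|U(T)f\|_{L^2(F^c)}\big)
\]
whenever $f\in L^2(\bR)$ and $|E|+|F|\leq m$.
\end{lemma}

\begin{proof}
Regard $G=2^{-1/2}(f,U(T)f)$ as a function on the disjoint union of two lines, and $\Omega=E\sqcup F$ as a subset of this union. The functions $G$ form a space $\M$ which is invariant under simultaneous translation of the two lines.

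If $\|G\|_{L^2(\Omega^c)}\leq\frac14\|G\|$ then $\|1_FU(T)1_Ef\|_2\geq\frac12\|f\|_2$. So, by Proposition \ref{p:HS}, a subspace $\M'$ of $\M$ on which this holds satisfies
\begin{equation}\label{e:dim}
\dim\M'\leq4\kappa^2|E||F|\leq\kappa^2|\Omega|^2.
\end{equation}

Call $m$ \emph{bad} if there are unit vectors $G_\nu\in\M$ and sets $\Omega_\nu$ of measure $m$ with $\|G_\nu\|_{L^2(\Omega_\nu^c)}\to0$. We must show that no $m$ is bad. By \eqref{e:dim} a bad value is at least $1/\kappa$. It is therefore enough to prove that if $m$ is bad, and $n>4\kappa^2m^2$ is an integer, then $(1-1/n)m$ is bad. For this step can be repeated with the same $n$.

For each $\nu$ choose translates $\Omega_{\nu,0}=\Omega_\nu,\Omega_{\nu,1},\dots,\Omega_{\nu,n}$ of $\Omega_\nu$ such that
\[
\Big|\Omega_{\nu,j}\setminus\bigcup_{i<j}\Omega_{\nu,i}\Big|=\frac mn,\qquad 1\leq j\leq n.
\]
This is possible because the left side is a continuous function of the translation, which vanishes at $0$ and tends to $m$ at infinity. The union of these sets has measure $2m$. Let $G_{\nu,0},\dots,G_{\nu,n}$ be the corresponding translates of $G_\nu$, and pass to a subsequence along which their Gram matrices converge.

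If the limit matrix were invertible then, for large $\nu$, \eqref{e:dim} would apply to the span of these vectors and the union of the sets. This would give $n+1\leq4\kappa^2m^2$, which is false. So the limit has a nonzero null vector. Its diagonal entries are $1$, and hence there are $j\geq1$ and scalars $\gamma_i$ with
\[
\Big\|G_{\nu,j}-\sum_{i<j}\gamma_iG_{\nu,i}\Big\|\to0.
\]
It follows that the norm of $G_{\nu,j}$ outside $\Omega_{\nu,j}\cap\bigcup_{i<j}\Omega_{\nu,i}$ tends to zero. This set has measure $(1-1/n)m$, which is therefore bad.
\end{proof}

\begin{thm}\label{t:obs}
For all $M,m>0$ there is a constant $C=C(\omega,g,s,T,M,m)$ such that
\[
\|u(0)\|_2\leq C\big(\|u(0)\|_{L^2(E^c)}+\|u(T)\|_{L^2(F^c)}\big)
\]
for all solutions $u$ of \eqref{e:main} with $\sup_t\|u(t)\|_{H^s}\leq M$, and all measurable sets with $|E|+|F|\leq m$.
\end{thm}

\begin{proof}
If not, there are such solutions $u_\nu$ and sets $E_\nu,F_\nu$ with $\lambda_\nu=\|u_\nu(0)\|_2>0$ and
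\begin{equation}\label{e:contra}
\|u_\nu(0)\|_{L^2(E_\nu^c)}+\|u_\nu(T)\|_{L^2(F_\nu^c)}\leq\lambda_\nu/\nu.
\end{equation}
We may assume that $\lambda_\nu$ converges to a limit $\lambda\in[0,M]$.

Suppose first that $\lambda=0$. We have $|g'(u_\nu)|\leq C|u_\nu|$ and $\|u_\nu(t)\|_2=\lambda_\nu$, and
\[
\|\partial u_\nu\|_\infty\leq C\|u_\nu\|_{H^2}\leq C\|u_\nu\|_2^{1/2}\|u_\nu\|_{H^4}^{1/2}\leq C\lambda_\nu^{1/2}.
\]
By Duhamel's formula $\|u_\nu(T)-U(T)u_\nu(0)\|_2\leq C\lambda_\nu^{3/2}$. Lemma \ref{l:linear} and \eqref{e:contra} then give $\lambda_\nu\leq C(\lambda_\nu/\nu+\lambda_\nu^{3/2})$, which is impossible for large $\nu$.

Suppose next that $\lambda>0$. For large $\nu$ we have $\|u_\nu(0)\|_{L^2(E_\nu)}\geq\lambda/2$. After translating $u_\nu$, $E_\nu$ and $F_\nu$ we may thus assume that $|u_\nu(0,0)|\geq\lambda/(2\sqrt m)$. The functions $u_\nu$, $\partial u_\nu$ and $\partial_tu_\nu$ are uniformly bounded. So a subsequence converges to a function $u$, locally uniformly on $[0,T]\times\bR$ and weak star in $L^\infty(0,T;H^s)$. The functions $g(u_\nu)$ are bounded in $L^\infty L^2$ and converge locally uniformly to $g(u)$. Hence $u$ is a solution, and $u(0,0)\neq0$.

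Let $t\in\{0,T\}$ and $\varepsilon>0$. By Fatou's lemma, Chebyshev's inequality and \eqref{e:contra},
\[
|\{x:|u(t,x)|>\varepsilon\}|\leq\liminf_\nu|\{x:|u_\nu(t,x)|>\varepsilon\}|\leq m.
\]
Letting $\varepsilon\to0$ we see that $u(0)$ and $u(T)$ vanish outside sets of measure at most $m$. This contradicts Theorem \ref{t:main}.
\end{proof}

\begin{rem}
Some dispersion is necessary for these results. If $\omega$ is linear then \eqref{e:main} is a scalar conservation law, and smooth solutions retain compact support. Our proof uses the condition $\alpha\geq1$ in two places, namely the kernel bound of Proposition \ref{p:HS} and the recovery of a whole derivative in Proposition \ref{p:key} and \eqref{e:gain}. Also, the proof of Theorem \ref{t:obs} gives no value for the constant. We leave the following questions.
\medskip

Question 1. Does Theorem \ref{t:main} hold for $\omega(\xi)=\xi|\xi|^\alpha$ with $0<\alpha<1$?
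\medskip

Question 2. Does it hold for all solutions of KdV and BO with initial values in $L^2(\bR)$?
\medskip

Question 3. How does the best constant in Theorem \ref{t:obs} grow with $M$ and $m$?
\end{rem}

\end{document}
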